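# The Turán Density of Tight Cycles in Higher Uniformities

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every $r\ge3$ and all sufficiently large $L$, we prove that the tight cycle $C_L^{(r)}$ has Turán density at most $1/2$, with equality exactly when $r/\gcd(r,L)$ is even. In that case the extremal $C_L^{(r)}$-hom-free hypergraphs are complete oddly bipartite, which proves a conjecture of Sankar in every even uniformity. For all sufficiently large odd $r$ and all long cycles of length coprime to $r$, we prove that the density and the recursive extremal structure are also as she conjectured. The main tool is a procedure that cancels edges against non-edges one coordinate at a time.

## 1 Introduction

For an $r$-uniform hypergraph, or *$r$-graph*, $F$, let $\mathrm{ex}(n,F)$ be the largest size of an $F$-free $r$-graph on $n$ vertices. The *Turán density* of $F$ is $\pi(F)=\lim_n \mathrm{ex}(n,F)/\binom nr$. For graph cycles it is $1/2$ when the length is odd and $0$ when the length is even.

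This paper concerns the same question for hypergraphs. The *tight cycle* $C_L^{(r)}$ has $L>r$ cyclically ordered vertices, and its edges are the sets of $r$ consecutive vertices. If $r\mid L$, its Turán density is zero by a theorem of Erdős [4]. Kamčev, Letzter, and Pokrovskiy [7] proved that $\pi(C_L^{(3)})=2\sqrt3-3$ for large $L$ not divisible by 3. Bodnár, León, Liu, and Pikhurko [1] extended this to all such $L\ge7$, and Graham settled $L=5$ (see [3]). Sankar [12] proved that $\pi(C_L^{(4)})=1/2$ for large $L$ not divisible by 4. Chen, Hou, Liu, Zhang, and Zhao [2] obtained this value for all $L\ge10$ with $L\equiv2\pmod4$.

For $r\ge5$ there are results on the codegree Turán density [6, 11] and the uniform Turán density [9]. To our knowledge, however, the Turán density itself was not known for any tight cycle with $r\ge5$ and $r\nmid L$.

For odd $r$, define
$$\pi_r=\frac12-\min_{0\le\alpha\le1/2}\frac{\alpha^r+(1-2\alpha)^r}{2(1-\alpha^r)}.$$
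Then $\pi_3=2\sqrt3-3$ and $\frac12-\pi_r=\Theta(3^{-r})$.

**Theorem 1.1.** *There are absolute constants $r_0$ and $C$ such that the following holds for every $r\ge3$ and every $L\ge L_0(r)$.*

1. *We have $\pi(C_L^{(r)})\le\frac12$, with equality if and only if $r/\gcd(r,L)$ is even.*
2. *If $r\ge r_0$ is odd and $\gcd(r,L)=1$, then $\pi(C_L^{(r)})=\pi_r$.*
3. *If $r$ is odd and $\gcd(r,L)=1$, then $\pi_r\le\pi(C_L^{(r)})\le\frac12-r^{-C}3^{-r}$.*

### 1.1 Extremal hypergraphs

An $r$-graph $G$ is *$F$-hom-free* if no map $V(F)\to V(G)$ sends every edge onto an edge. It is *extremal* if it has the most edges among such $r$-graphs on its vertex set.

Given a partition $V=A\cup B$, the *complete oddly bipartite* $r$-graph $G^{\mathrm{odd}}(A,B)$ consists of the $r$-sets with an odd number of vertices in $A$. For even $r$ it is known from work of Frankl [5] and Keevash and Sudakov [8] on expanded triangles. Let $T(A,B)$ be obtained from it by removing the edges contained in $A$. For even $r$, nothing is removed.

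**Theorem 1.2.** *Let $L$ and $n$ be sufficiently large in terms of $r\ge3$, and let $G$ be an extremal $C_L^{(r)}$-hom-free $r$-graph on $n$ vertices.*

1. *If $r/\gcd(r,L)$ is even, then $G$ is complete oddly bipartite.*
2. *If $r\ge r_0$ is odd and $\gcd(r,L)=1$, then $G=T(A,B)\cup G[A]$ for a partition with $|A|\le n/2$, and $G[A]$ is again extremal.*

Sankar [12, Conjecture 7.4] conjectured these descriptions for all $r$ and all long $L$ coprime to $r$. Part (1) proves the conjecture for every even $r$, and for more lengths. Iterating part (2) gives her construction for odd $r\ge r_0$, apart from the edges inside a final part of bounded size. We do not settle the finitely many odd $r$ with $5\le r<r_0$.

### 1.2 Generalizing the bound for bipartite graphs

Sankar associates to each ordered edge $\mathbf x$ a *tight connectivity group* $\mathrm{tc}(\mathbf x)\le S_r$. It consists of the reorderings of $\mathbf x$ that can be reached through ordered edges by replacing one vertex at a time. We call an $r$-graph *split* if none of these groups equals $S_r$. A graph is split exactly when it is bipartite, so the next theorem extends the bound $n^2/4$.

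**Theorem 1.3.** *A split $r$-graph on $n$ vertices has at most $n^r/(2\cdot r!)$ edges.*

The proof is short and needs no classification of subgroups. Together with the stability result in Theorem 4.1, it addresses [12, Problem 7.3], which asks for more natural proofs in uniformity 4.

**Outline.** Section 2 describes the strategy and collects preliminaries. Section 3 proves Theorem 1.3, and Section 4 proves stability. Section 5 proves Theorems 1.1 and 1.2. Section 6 lists the remaining cases.

## 2 Framework and Preliminaries

As in [7, 12], we first forbid a whole family of cycles and then pass to one long cycle by a stability argument.

**Step 1 (Section 3).** Cancel the edges of a split hypergraph against its non-edges, and show that no edge survives.

**Step 2 (Section 4).** Show that a split $r$-graph of density $(1-\ell)/2$ is within distance $r^{O(1)}\ell$ of a parity construction. The linear dependence on $\ell$ is needed for odd $r$, where $\ell$ is of order $3^{-r}$.

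**Step 3 (Section 5).** Show that any deviation from the parity construction loses more edges than it gains.

### 2.1 Notation

Throughout, $r\ge3$ and $|V|=n$. We identify a hypergraph with its edge set and write $\mu$ for the uniform probability measure on a finite product. Implied constants in exponents are absolute.

A *line in direction $i$* in a product is obtained by fixing all coordinates except the $i$th. Two points are *adjacent* if they lie on a common line, so each point is adjacent to itself. Components and distances in a subset of a product refer to this adjacency.

A set $E\subseteq V^r$ is *symmetric* if it is invariant under permuting coordinates. We allow tuples with repeated entries. The main example is the set $\vec E(G)$ of orderings of edges of an $r$-graph $G$, and we write $\mu(G)=\mu(\vec E(G))$.

The group $S_r$ permutes the components of a symmetric set $E$, and $\mathrm{tc}(\mathbf x)$ is the stabilizer of the component containing $\mathbf x$. Call positions $i,j$ equivalent if $i=j$ or $(i\,j)\in\mathrm{tc}(\mathbf x)$. The equivalence classes are the *blocks* of $\mathbf x$, or of its component. We call $E$ *split* if every component has at least two blocks. This agrees with Section 1.2, since transpositions generate $S_r$. An $r$-graph is *$M$-split* if all its subgraphs on at most $M$ vertices are split.

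### 2.2 Preliminaries

Let $\mathrm{cyc}=(1\,2\cdots r)$. The following facts are Lemmas 2.2 and 2.4 and Propositions 2.3 and 3.9 of [12].

**Lemma 2.1.**

1. *The densities of extremal $F$-hom-free $r$-graphs tend to $\pi(F)$ as $n\to\infty$.*
2. *Any two vertex degrees in such an $r$-graph differ by at most $\binom n{r-2}$.*
3. *There is a homomorphism $C_L^{(r)}\to G$ for some $L\equiv k\pmod r$ if and only if $\mathrm{cyc}^k\in\mathrm{tc}(\mathbf x)$ for some $\mathbf x\in\vec E(G)$. In that case there is one for every sufficiently large $L\equiv k\pmod r$.*

The next argument comes from [12, Proposition 4.1].

**Lemma 2.2.** *If every line meeting $X\subseteq V^r$ contains at least $\epsilon n$ points of $X$, then each component of $X$ has diameter at most $(2r+1)\epsilon^{-r}$.*

*Proof.* Replacing the coordinates in turn shows that every ball of radius $r$ has at least $(\epsilon n)^r$ points. Along a shortest path, the balls around every $(2r+1)$th point are disjoint. ∎

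To *$\epsilon$-prune* an $r$-graph, repeatedly find an $(r-1)$-set lying in between $1$ and $\epsilon n$ edges and delete those edges. This removes measure at most $r\epsilon$, and Lemma 2.2 applies to the result.

**Corollary 2.3.** *Fix $r$, $M$, and $\epsilon>0$, and let $L$ be sufficiently large. Every $C_L^{(r)}$-hom-free $r$-graph $G$ is $M$-split and has a split subgraph $G'$ with $\mu(G')\ge\mu(G)-r\epsilon$.*

*Proof.* There are finitely many non-split $r$-graphs on at most $M$ vertices. By Lemma 2.1(3), each admits a homomorphism from every sufficiently long tight cycle. This proves the first assertion.

Obtain $G'$ by $\epsilon$-pruning. If $G'$ were not split, Lemma 2.2 would give a non-split subgraph whose order is bounded in terms of $r$ and $\epsilon$. This contradicts the first assertion for a suitable $M$. ∎

**Proposition 2.4.** *Let $m=r/\gcd(r,L)$. If $m$ is even, then $T(A,B)$ is $C_L^{(r)}$-hom-free. If $m=r$ is odd, then so is $T(A,B)\cup H$ for every $C_L^{(r)}$-hom-free $H$ on $A$.*

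*Proof.* For an ordered edge of $T(A,B)$, the set of positions occupied by $A$ is constant on its component. This set has odd size less than $r$. All cycles of the permutation $\mathrm{cyc}^L$ have length $m$, so $\mathrm{cyc}^L$ cannot preserve the set. Now apply Lemma 2.1(3).

For odd $r$, every edge of $T(A,B)$ has at least two vertices in $B$. Hence the image of a tight cycle cannot use edges of both $T(A,B)$ and $H$. ∎

We also use two standard inequalities. The first follows by resampling the coordinates one at a time.

**Lemma 2.5.** *Suppose that resampling any one coordinate changes $h:V^k\to\{\pm1\}$ with probability at most $\omega$. Then $\Pr[h(f)\ne h(f')]\le k\omega$ for independent uniform $f,f'$. In particular, $h$ is constant outside a set of measure at most $k\omega$.*

**Lemma 2.6** (Loomis–Whitney [10]). *If $Y\subseteq V^k$ meets $y_i$ lines in direction $i$, then $\prod_{i=1}^k y_i\ge|Y|^{k-1}$.*

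## 3 Cancelling Edges Against Non-Edges

**Definition 3.1.** A *signing* of $V_1\times\dots\times V_k$ is a function $\psi$ with values in $\{-1,0,1\}$, together with a coloring of its positive points, such that any point adjacent to two positive points of different colors is negative.

In particular, adjacent positive points have the same color. For $f\in V_2\times\dots\times V_k$, put
$$N^\pm(f)=\{v\in V_1:\psi(v,f)=\pm1\}.$$
If $N^+(f)\neq\emptyset$, the *color of $f$* is the common color of the positive points $(v,f)$. The definition gives
$$N^+(f)\subseteq N^-(f')\quad\text{and}\quad N^+(f')\subseteq N^-(f)\qquad\text{for adjacent $f,f'$ of different colors.}\tag{3.1}$$

For $0<t\le1$, call $f$ *$t$-positive* if $|N^-(f)|<t|N^+(f)|$, and *$t$-negative* if $|N^+(f)|<t|N^-(f)|$. In the situation of (3.1), if $f$ is $t$-positive then $f'$ is $t$-negative.

Let $p(t)$ be the measure of the positive points $(v,f)$ with $f$ $t$-positive. Let $q(t)$ be the measure of the negative points $(v,f)$ with $f$ $t$-negative. A line with $a$ positive and $b<a$ negative points is $t$-positive for a fraction $1-b/a$ of all $t$, and $a(1-b/a)=a-b$. The same calculation holds with the signs reversed, so
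$$\int_0^1\big(p(t)-q(t)\big)\,dt=\mathbb E\psi.\tag{3.2}$$

Write $\tau_i=(i\ \,i{+}1)$. A signing is *tame* if there is a set $I\subseteq[k-1]$ with these two properties:

- For each $i\in I$, we have $V_i=V_{i+1}$ and $\psi\circ\tau_i=\psi$.
- If $\mathbf x=(v,f)$ is positive and $f$ is $1$-positive, then $\mathbf x$ and $\tau_i\mathbf x$ have different colors for some $i\in I$.

**Lemma 3.2.** *A tame signing satisfies $p(t)\le q(t)$ for all $t\in(0,1]$. In particular, $\mathbb E\psi\le0$.*

*Proof.* For any signing $\psi$, define its *reduction* at $(v,t)\in V_1\times(0,1]$ by
$$\psi'(f)=\begin{cases}1&\text{if $\psi(v,f)=1$ and $f$ is $t$-positive,}\\-1&\text{if $\psi(v,f)=-1$ and $f$ is $t$-negative,}\\0&\text{otherwise.}\end{cases}$$
A positive point $f$ keeps the color of $(v,f)$.

We check that $\psi'$ is a signing. Suppose that $f$ is adjacent to positive points $f_1,f_2$ of $\psi'$ with different colors. Then $\psi(v,f)=-1$. If $N^+(f)$ is empty, then $f$ is $t$-negative. Otherwise the color of $f$ differs from that of some $f_j$, and $f$ is $t$-negative by (3.1). In both cases $\psi'(f)=-1$.

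Now fix $t_1=t$. Choose $v_i\in V_i$ for all $i$, and $t_2,\dots,t_k\in(0,1]$, uniformly and independently. Let $\psi_0=\psi$, and let $\psi_i$ be the reduction of $\psi_{i-1}$ at $(v_i,t_i)$. Thus $\psi_k$ is a single number. The expected mean of $\psi_1$ is $p(t)-q(t)$, and by (3.2) each later reduction preserves the expected mean. It therefore suffices to show that $\psi_k$ never equals $1$.

Suppose that $\psi_k=1$. Then $\psi_j(v_{j+1},\dots,v_k)=1$ for every $j$. In particular, $\mathbf v=(v_1,\dots,v_k)$ is positive and $(v_2,\dots,v_k)$ is $1$-positive. Choose $i\in I$ such that $\mathbf v$ and $\tau_i\mathbf v$ have different colors, and set
$$\phi(x,y)=\psi_{i-1}(x,y,v_{i+2},\dots,v_k),\qquad \phi'(y)=\psi_i(y,v_{i+2},\dots,v_k).$$
Then $\phi$ is a signing of $V_i\times V_i$, and $\phi'$ is its reduction at $(v_i,t_i)$. The first $i-1$ reductions preserve invariance under $\tau_i$, so $\phi(x,y)=\phi(y,x)$. Since $\psi_{i+1}(v_{i+2},\dots,v_k)=1$, we have $\sum_y\phi'(y)>0$.

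Working with $\phi$, put $P=N^+(v_{i+1})$ and $Q=N^-(v_{i+1})$. Then $v_i\in P$ and $|Q|<t_i|P|$. For each $x\in P$, the point $(v_{i+1},x)$ is positive and adjacent to $(v_{i+1},v_i)$. Its color therefore differs from that of $(v_i,v_{i+1})$. By (3.1),
$$P\subseteq N^-(x)\quad\text{and}\quad N^+(x)\subseteq Q\qquad\text{for all }x\in P.$$
It follows that $\phi'(x)=-1$ for every $x\in P$. On the other hand, $\phi'(y)=1$ implies $\phi(v_i,y)=1$, and hence $y\in N^+(v_i)\subseteq Q$. Thus $\sum_y\phi'(y)\le|Q|-|P|<0$, a contradiction. ∎

The following corollary contains Theorem 1.3.

**Corollary 3.3.** *Every split symmetric set $E\subseteq V^r$ satisfies $\mu(E)\le1/2$.*

*Proof.* Take $\psi=1$ on $E$ and $\psi=-1$ elsewhere, and color each point of $E$ by its component. This is a signing. It is tame with $I=[r-1]$, because the $\tau_i$ generate $S_r$. ∎

For stability we need one more consequence. Call a signing of $V^k$ *symmetric* if $S_k$ preserves $\psi$ and permutes the color classes.

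**Lemma 3.4.** *A tame symmetric signing of $V^k$ satisfies $q\big(\frac1{4k}\big)\le8k\,|\mathbb E\psi|$.*

*Proof.* Let $(v,f)$ be counted by $p(t)$. By tameness, its color is not fixed by all of $S_k$, so some transposition $(1\,j)$ changes it. Write $(v',f')=(1\,j)(v,f)$. Then $f$ and $f'$ are adjacent and have different colors, so $f'$ is $t$-negative.

The positive points $(v',f')$ with $f'$ $t$-negative have measure at most $t\,q(t)$. Hence $p(t)\le(k-1)t\,q(t)$. For $t\le\frac1{2k}$ this gives $q(t)-p(t)\ge q(t)/2$. Since $q$ is nondecreasing and $q-p\ge0$ everywhere, integrating over $[\frac1{4k},\frac1{2k}]$ and using (3.2) proves the lemma. ∎

## 4 Stability

**Theorem 4.1.** *Let $E\subseteq V^r$ be split and symmetric, with $\mu(E)=(1-\ell)/2$. There is $A\subseteq V$ such that $E$ differs on a set of measure at most $r^{O(1)}\ell$ either from the set of tuples with an odd number of entries in $A$, or from its complement.*

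By Corollary 3.3, enlarging $E$ to a maximal split symmetric set adds measure at most $\ell/2$. We may therefore assume that $E$ is maximal. Then
$$\text{if one component $K$ of $E$ meets all $r$ lines through $\mathbf g$, then }\mathbf g\in E.\tag{4.1}$$
Indeed, all neighbors of $\sigma\mathbf g$ in $E$ lie in $\sigma K$, and distinct reorderings of $\mathbf g$ are not adjacent. Adding all these reorderings neither merges nor creates components, so the set stays split.

### 4.1 Rare configurations in links

For $W\in V^{r-2}$, the *link* $H_W$ is the graph on $V$, with loops allowed, in which $xy$ is an edge when $(x,y,W)\in E$. Within a link, write $N(x)$ for the neighborhood of $x$, and put $d(x)=|N(x)|/n$.

If $N(x)\ne\emptyset$, the *color* $\kappa(x)$ is the component of $E$ meeting the line $(\cdot,x,W)$. Vertices of different colors have disjoint neighborhoods. If $xy$ is an edge, then $\kappa(y)=\tau_1\kappa(x)$. Call $x$ *inner* if $\tau_1\kappa(x)=\kappa(x)$, and *cross* otherwise. The two ends of an edge are either both inner with the same color, or both cross with different colors.

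For $\mathbf e\in E$, let $N_i(\mathbf e)$ be the set of vertices that can replace its $i$th entry within $E$. If $i,j$ lie in different blocks, then $e_i,e_j$ have different colors in the link of the other entries. Thus
$$N_i(\mathbf e)\cap N_j(\mathbf e)=\emptyset\qquad\text{when $i,j$ lie in different blocks.}\tag{4.2}$$

Below, $W,x,y,u$ are uniform and independent.

**Obstruction 1.** *The probability that $d(x)\le\frac1{5r}$ in $H_W$ is at most $9r\ell$.*

*Proof.* For the signing of Corollary 3.3, such a tuple $(x,W)$ is $\frac1{4r}$-negative, and at least $14/15$ of its line is negative. Apply Lemma 3.4. ∎

**Obstruction 2.** *With probability at least $1-16r\ell$, the following holds in $H_W$. If $d(u)<0.4$ and $x,y\notin N(u)$, then $x$ and $y$ have a common neighbor, and hence the same color.*

*Proof.* For $f\in V^{r-1}$, write $N(f)=\{v:(v,f)\in E\}$ and $d(f)=|N(f)|/n$. Fix $x,y$ and $\theta\in(0,\frac12]$. Define $\psi$ on $V^{r-1}$ by
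$$\psi(f)=\begin{cases}1&\text{if $x,y\in N(f)$ and $d(f)>1-\theta$,}\\-1&\text{if $x,y\notin N(f)$ and $d(f)<\theta$,}\\0&\text{otherwise.}\end{cases}$$
Color a positive $f$ by the component of $(x,f)$ in $E$. If $f$ is adjacent to positive points $f_1,f_2$ of different colors, then $N(f)$ is disjoint from $N(f_1)$ or from $N(f_2)$, so $f$ is negative. Hence $\psi$ is a symmetric signing.

To check tameness, suppose the color of a positive point $(z,W)$ is fixed by all of $S_{r-1}$. Since $E$ is split, $z$ must be cross in $H_W$. Every $w\in N(z)$ then has $N(w)\cap N(z)=\emptyset$, so $(w,W)$ is negative. As $d(z)>1/2$, the tuple $W$ is not $1$-positive. Thus $\psi$ is tame.

Let $s(\theta)$ be the average of $-\mathbb E\psi$ over $x,y$. It is nonnegative by Lemma 3.2, and
$$s(\theta)=\mathbb E_f\big[(1-d(f))^2\mathbf 1_{d(f)<\theta}-d(f)^2\mathbf 1_{d(f)>1-\theta}\big].$$
The weight $w(\theta)=2\theta/(1-\theta)^3$ satisfies $\int_a^{1/2}w=(1-2a)/(1-a)^2$. Consequently,
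$$\int_0^{1/2}w(\theta)s(\theta)\,d\theta=\mathbb E_f[1-2d(f)]=\ell.$$
Since $\int_{0.4}^{0.5}w=5/9$, some $\theta\ge0.4$ has $s(\theta)\le2\ell$.

Fix this $\theta$. If the stated property fails, then $(u,W)$ is negative and the line $(\cdot,W)$ has no positive point. Applying Lemma 3.4 and averaging over $x,y$ bounds the probability of this by $8(r-1)\cdot2\ell$. ∎

### 4.2 Proof of Theorem 4.1

Call an event *negligible* if its probability is at most $r^{O(1)}\ell$. The next four claims concern independent uniform vertices and tuples. Each is asserted outside a negligible event.

Their proofs start with $r+O(1)$ independent vertices and *pick* $O(1)$ more. Each new vertex is uniform in a set of density at least $1/(5r)$ determined by the earlier ones. By Obstruction 1, neighborhoods are such sets outside a negligible event. Every outcome is then at most $(5r)^{O(1)}$ times as likely as under the uniform distribution. There are only $r^{O(1)}$ ways to select, from these random vertices, an unordered $(r-2)$-tuple and a bounded number of others. At the cost of a negligible event, we may thus apply the obstructions and earlier claims to all such selections.

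**Claim 4.2.** *The vertices $x,y,u$ have at most two colors in $H_W$.*

*Proof.* Otherwise their neighborhoods are disjoint, and we may assume $d(u)\le1/3$. Pick $x'\in N(x)$ and $y'\in N(y)$. These vertices lie outside $N(u)$ and have different colors, contrary to Obstruction 2. ∎

**Claim 4.3.** *If $\mathbf e\in V^r$ lies in $E$, then it has exactly two blocks.*

*Proof.* Suppose $i,j,h$ lie in three different blocks. By (4.2), we may assume $|N_i(\mathbf e)|\le n/3$. Pick $y\in N_h(\mathbf e)$, and work in the link of the entries other than $a=e_i$ and $b=e_j$. There $ab$ is an edge, $\kappa(a)\ne\kappa(b)$, $d(b)\le1/3$, and $y\notin N(a)\cup N(b)$. Obstruction 2 with $u=y$ gives $d(y)\ge0.4$.

Pick $x\in N(a)$. Then $x\notin N(b)$ and $\kappa(x)=\kappa(b)$. Obstruction 2 with $u=b$ gives $\kappa(y)=\kappa(x)$.

Finally, pick $y'\in N(y)\setminus N(b)$, a set of density at least $1/15\ge1/(5r)$. Then $\kappa(y')=\kappa(a)\ne\kappa(x)$, although $x,y'\notin N(b)$. This contradicts Obstruction 2. ∎

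**Claim 4.4.** *If $\mathbf e\in E$ and $i,j$ lie in different blocks, then $y\in N_i(\mathbf e)\cup N_j(\mathbf e)$.*

*Proof.* First consider a uniform tuple $\mathbf g$, and let $K_a$ be the component meeting its line in direction $a$. For all positions $a\ne b$,
$$(a\,b)K_a\ne K_a\quad\Longrightarrow\quad K_b\in\{K_a,(a\,b)K_a\}.\tag{4.3}$$
To see this, reorder so that $(a,b)=(1,2)$. In the link of the remaining entries, $g_2$ has color $K_1$, a picked neighbor of $g_2$ has color $\tau_1K_1$, and $g_1$ has color $\tau_1K_2$. Claim 4.2 and a union bound over $a,b$ give (4.3).

Now let $K$ be the component of $\mathbf e$. By Claim 4.2, in the link of the entries other than $e_i,e_j$, the vertex $y$ has the color of one of them, say $e_i$. Let $\mathbf g$ be $\mathbf e$ with its $i$th entry replaced by $y$. Then $K_i=K_j=K$.

Consider another position $h$. By Claim 4.3, it lies in the block of $i$ or of $j$. The two cases are symmetric, so assume it lies in the block of $i$. By (4.3), $K_h$ is $K$ or $(h\,j)K$. In the latter case, $h$ and $i$ lie in different blocks of $K_h$. By (4.3) again, they lie in different blocks of $K_i=K$, a contradiction.

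Thus $K_h=K$ for all $h$, and $\mathbf g\in E$ by (4.1). ∎

**Claim 4.5.** *In $H_W$, the vertices $x,y$ are both cross or both inner. If they are cross, then $xy$ is an edge exactly when their colors differ. If they are inner, then $xy$ is an edge exactly when their colors agree.*

*Proof.* We have already seen this when $xy$ is an edge, so suppose it is not. Pick $x'\in N(x)$ and $y'\in N(y)$. If $x$ is cross, Claim 4.4 gives $y\in N(x')$, and so $\kappa(y)=\kappa(x)$. The same argument applies if $y$ is cross.

It remains to rule out that $x,y$ are inner with the same color $K$. Positions $1,2$ share a block of $K$. After reordering $W$, we may assume that position $3$ lies in another block. Write $W=(w,W')$. Applying Claim 4.4 to $(x',x,W)$ and $y$, and then to $(y',y,W)$ and $x$, gives
$$(x',x,y,W')\in K\qquad\text{and}\qquad(y',y,x,W')\in K.$$
Applying $(2\,3)$ to the second tuple gives a neighbor of the first. Hence $(2\,3)K=K$, a contradiction. ∎

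*Proof of Theorem 4.1.* Let $\chi=-1$ on $E$ and $\chi=1$ elsewhere. By Claims 4.2 and 4.5, outside a negligible event, an even number of $xz,yz,xw,yw$ are edges of $H_W$. Thus resampling one coordinate of $f$ changes $\chi(x,f)\chi(y,f)$ with negligible probability. By Lemma 2.5, averaged over $x,y$, we have
$$\chi(x,f)\chi(y,f)=\chi(x,f')\chi(y,f')$$
outside a negligible event.

Fix $f'$ for which the failure probability is negligible, and put $\sigma(v)=\chi(v,f')$. The symmetric function $\chi(\mathbf v)\prod_i\sigma(v_i)$ changes with negligible probability when one coordinate is resampled. By Lemma 2.5, it is constant outside a set of measure $r^{O(1)}\ell$. Take $A=\sigma^{-1}(-1)$. ∎

**Corollary 4.6.** *Let $\lambda>0$, and if $r$ is even assume that $\lambda$ is sufficiently small in terms of $r$. Let $L$ be sufficiently large in terms of $r$ and $\lambda$. If $G$ is $C_L^{(r)}$-hom-free and $\mu(G)\ge\frac12-2\lambda^r$, then there is a partition $V=A\cup B$, with $\alpha=|A|/n$, such that*
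$$\mu\big(G\triangle G^{\mathrm{odd}}(A,B)\big)\le r^{O(1)}\lambda^r\qquad\text{and}\qquad|1-2\alpha|^r\le r^{O(1)}\lambda^r.$$
*If $r$ is odd, then also $\alpha^r\le r^{O(1)}\lambda^r$.*

*Proof.* By Corollary 2.3, there is a split $G'\subseteq G$ with $\mu(G\setminus G')\le\lambda^r$. Apply Theorem 4.1 to it. By Corollary 3.3, $\vec E(G')$ contains at most half of $A^r$ and at most half of $B^r$.

If $r$ is even, the even parity class contains $A^r\cup B^r$. Its distance from $\vec E(G')$ is therefore at least $2^{-r}$, so the odd class is the one that occurs. If $r$ is odd, we obtain the odd class by exchanging $A$ and $B$ if necessary. That class contains $A^r$, which gives the bound on $\alpha^r$.

Finally, the odd class has measure $\frac12(1-(1-2\alpha)^r)$, which gives the bound on $|1-2\alpha|^r$. ∎

## 5 The Extremal $C_L^{(r)}$-hom-free Hypergraphs

We first deduce the densities from Theorem 1.2.

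*Proof of Theorem 1.1 from Theorem 1.2.* Write $\pi=\pi(C_L^{(r)})$ and $m=r/\gcd(r,L)$. We use Lemma 2.1(1) throughout.

Suppose $r$ is odd. Since $\max(\alpha,|1-2\alpha|)\ge1/3$, the conclusion of Corollary 4.6 is impossible when $\lambda^r=r^{-C}3^{-r}$ and $C$ is large enough. Hence $\pi\le\frac12-r^{-C}3^{-r}$ for all large $L$. If $m=r$, Proposition 2.4 gives
$$\pi\ge\tfrac12\big(1-(1-2\alpha)^r\big)-\alpha^r+\alpha^r\pi\qquad\text{for all }\alpha\in[0,\tfrac12],$$
which rearranges to $\pi\ge\pi_r$. If also $r\ge r_0$, Theorem 1.2(2) gives equality at a limit point $\alpha$ of the ratios $|A|/n$. Thus $\pi=\pi_r$.

Suppose $r$ is even. If $m$ is even, Proposition 2.4 and Theorem 1.2(1) give $\pi=1/2$. Now let $m$ be odd, and suppose $\pi\ge1/2$. Apply Corollary 4.6, with $\lambda$ very small in terms of $r$, to a large extremal $G$. With positive probability, $r$ random vertices from each part span a copy of the complete oddly bipartite $r$-graph in $G$.

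Take an edge of this copy with $m$ vertices in $A$. Each part has a vertex outside this edge, so any two entries from the same part can be exchanged in three moves. The group of the edge therefore contains $S_m\times S_{r-m}$, and hence a conjugate of $\mathrm{cyc}^L$. For large $L$ this contradicts Lemma 2.1(3). ∎

### 5.1 Preliminaries

We now prove Theorem 1.2. For even $r$, choose $\lambda$ sufficiently small in terms of $r$. For odd $r\ge r_0$, put $\lambda=1/3$. Then choose $M$, and afterwards $L$ and $n$, sufficiently large. Call a quantity *small* if it is at most $r^{O(1)}\lambda^{r-1}$.

Let $G$ be as in the theorem. It is $M$-split by Corollary 2.3. Proposition 2.4, with $|A|\approx n/2$ or $|A|\approx n/3$, gives $\mu(G)\ge\frac12-2\lambda^r$.

Take the partition supplied by Corollary 4.6. For even $r$, $\alpha$ is close to $1/2$, and we may assume $\alpha\le1/2$. For odd $r$,
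$$\alpha=\tfrac13+O\big(\tfrac{\log r}r\big).\tag{5.1}$$
In both cases each part has at least $0.3n$ vertices, and $(1-2\alpha)^{r-1}$ is small.

Write $T=T(A,B)$. The *level* of a set is its number of vertices in $A$. Let $\mathcal B$ be the set of edges of $G$ at even levels; we call these edges *bad*. Our goal is to prove
$$|\mathcal B|\le0.95\,|T\setminus G|.\tag{5.2}$$

Put $\epsilon=1/(400r)$, and obtain $G_1$ by $\epsilon$-pruning $G\cap T$. Each block of an edge $e$ in $G_1$ is contained in $e\cap A$ or in $e\cap B$. Define the *core* $T^*$ to consist of the edges of $G_1$ whose blocks in $G_1$ are exactly these two sets.

**Claim 5.1.** $|T\setminus T^*|\le2.1\,|T\setminus G|$.

*Proof.* Each $(r-1)$-set used in the pruning lies in at least $n/4$ members of $T$, all outside $G_1$. There are thus at most $4r|T\setminus G_1|/n$ such sets, and at most $0.01|T\setminus G_1|$ edges are deleted. Hence $|T\setminus G_1|\le|T\setminus G|/0.99$.

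For odd $c<r$, define a signing of $A^c\times B^{r-c}$ as follows. The positive points are the orderings of edges of $G_1\setminus T^*$, colored by their components in $\vec E(G_1)$. The negative points are the points outside $\vec E(G_1)$ that are adjacent to a positive point. This signing is tame with $I=[r-1]\setminus\{c\}$. By Lemma 3.2, it has at least as many negative points as positive points.

A line containing a positive point contains at least $\epsilon n$ positive points and fewer than $r$ tuples with repeated entries. So the number of negative points with repeated entries is at most $r^2/(\epsilon n)$ times the number of positive points. All other negative points are orderings of members of $T\setminus G_1$. Dividing by $c!(r-c)!$ and summing over $c$ gives $|G_1\setminus T^*|\le1.01|T\setminus G_1|$. The claim follows. ∎

Call an $(r-1)$-set *anchored* if it lies in a core edge. Call a line *anchored* if its fixed entries form an anchored set. An ordered edge of $G$ on an anchored line *inherits* a partition of $[r]$ into two nonempty parts, namely the blocks of an ordered core edge on that line.

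**Obstruction 3.** *Partitions inherited by ordered edges at distance at most $200$ in $\vec E(G)$ are equal.*

*Proof.* By Lemma 2.2, the blocks of a core edge are witnessed by a subgraph whose order is bounded in terms of $r$. Take the two witnesses together with the connecting path. If the partitions differ, the transpositions within their parts generate $S_r$. We obtain a non-split subgraph on at most $M$ vertices, a contradiction. ∎

Suppose a bad ordered edge lies on an anchored line in direction $j$. The partition it inherits is its own partition into $A$-positions and $B$-positions, with $j$ moved to the other side. Since $r\ge3$, different directions give different partitions. In particular, a bad edge contains at most one anchored set.

### 5.2 Proof of Theorem 1.2

**Claim 5.2.** *After moving a small proportion of the vertices between $A$ and $B$, every vertex lies in at most $\eta n^{r-1}/(r-1)!$ bad edges, where $\eta$ is small.*

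*Proof.* Every unanchored $(r-1)$-set lies in at least $n/4$ members of $T\setminus T^*$, unless $r$ is odd and the set lies in $A$. By Claim 5.1 and Corollary 4.6, only a small proportion of $(r-1)$-tuples are unanchored.

Fix a vertex $u$. For $f\in V^{r-1}$, let $\phi(f)=1$ if $f$ is anchored and $(u,f)\in\vec E(G)$, and let $\phi(f)=0$ otherwise. By Lemma 2.1(2), $\mathbb E[1-2\phi]$ is at most a small quantity.

For $a\in A$ and $b\in B$, we cannot have $\phi(a,W)=\phi(b,W)=1$. Otherwise the adjacent edges $(u,a,W)$ and $(u,b,W)$ would inherit partitions that differ by moving exactly the first two positions. This contradicts Obstruction 3.

Generate a uniform $f$ as follows. Declare each coordinate *free* independently with probability $2\alpha$. For a free coordinate, choose $A$ or $B$ by a fair coin and take a uniform vertex of that part. For any other coordinate, take a uniform vertex of $B$.

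Condition on a nonempty set of free coordinates. Averaging over one of its coins shows that $1-2\phi$ has nonnegative conditional mean. Keeping only the cases where the first coordinate is free or no coordinate is free, we obtain
$$\mathbb E[1-2\phi]\ge2\alpha\Pr[\phi(a,W)=\phi(b,W)]-(1-2\alpha)^{r-1},$$
where $a\in A$, $b\in B$, and $W\in V^{r-2}$ are uniform. The probability in this display is therefore small.

Let $h(f)$ be $1-2\phi(f)$, multiplied by $-1$ once for each entry of $f$ in $A$. We have shown that $\Pr[h(a,W)\ne h(b,W)]$ is small. Two vertices from the same part can be compared through a random vertex of the other part, so resampling any coordinate changes $h$ with small probability. By Lemma 2.5, the link of $u$ is within small distance of the tuples of even level, or of those of odd level.

Assign $u$ to the new $A$ in the first case and to the new $B$ in the second. A vertex that changes sides has a link of measure at least $1/2$ in $G\triangle G^{\mathrm{odd}}(A,B)$. Hence only a small proportion of vertices move, and only a small proportion of tuples change level. ∎

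From now on we use the new partition and define $T$, $\mathcal B$, and $T^*$ afresh. Equation (5.1), Claim 5.1, and Obstruction 3 still hold. Let $b_c$ be the number of bad edges at level $c$. Let $m_c$ be the number of members of $T\setminus T^*$ at level $c$.

**Claim 5.3.** *For every even $c$, we have $m_{c-1}+m_{c+1}\ge4.5\,b_c$.*

*Proof.* First suppose $c=r-1$, so that $r$ is odd. A bad edge at this level contains at least $r-2$ unanchored $(r-1)$-sets that include its vertex in $B$. Each such set lies in at most $|A|$ bad edges and in $|B|-1$ sets counted by $m_{r-2}$. Each of the latter contains at most two such sets. Therefore
$$m_{r-2}\ge(r-2)\frac{|B|-1}{2|A|}\,b_{r-1}\ge4.5\,b_{r-1}.$$

Now suppose $c\ne r-1$. Let $X\subseteq A^c\times B^{r-c}$ be the set of orderings of bad edges in this product, so $|X|=c!(r-c)!\,b_c$.

We begin by dividing most of $X$ into slices. Let $X_0$ be the set of points of $X$ on anchored lines, and let $X_k$ be the set of points at distance exactly $k$ from $X_0$ in $X$. Choose $1\le k\le100$ with $|X_k|\le|X|/100$.

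Label each point at distance less than $k$ by the direction of the anchored line through a nearest point of $X_0$. By Obstruction 3, the label is well defined and adjacent labeled points have the same label. Each component of $X\setminus X_k$ is either entirely labeled or meets no anchored line. In either case there is a direction $j$ such that all anchored lines meeting the component have direction $j$.

Divide each component into *slices* according to its $j$th coordinate. A line that meets a slice in a direction other than $j$ is unanchored and meets no other slice.

Give a line in direction $i$ the weight
$$w_A=\frac{|B|-r}{r-c+1}\quad\text{if }i\le c,\qquad\qquad w_B=\frac{|A|-r}{c+1}\quad\text{if }i>c.$$
An unanchored $(r-1)$-set at level $c-1$ lies in at least $|B|-r$ sets counted by $m_{c-1}$. Each of these contains $r-c+1$ subsets of size $r-1$ at that level. The analogous count holds for $(r-1)$-sets at level $c$ and $m_{c+1}$. Each $(r-1)$-set at level $c-1$ or $c$ gives $c!(r-c)!$ lines of the product. Hence the unanchored lines meeting $X$ have total weight at most
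$$c!(r-c)!\,(m_{c-1}+m_{c+1}).\tag{5.3}$$

Consider a slice $Y$. Of its $r-1$ unfixed coordinates, some number $a\in\{c-1,c\}$ lie in $A$. By Claim 5.2, applied to the fixed vertex, $\binom{r-1}a|Y|\le\eta n^{r-1}$. By Lemma 2.6 and the AM–GM inequality, the lines meeting $Y$ in its unfixed directions have total weight at least $\Lambda|Y|$, where
$$\Lambda=(r-1)\left(\frac1\eta\binom{r-1}a\Big(\frac{w_A}n\Big)^a\Big(\frac{w_B}n\Big)^{r-1-a}\right)^{1/(r-1)}.$$

We claim that $\Lambda\ge4.9$. For even $r$ this holds once $\lambda$ is small enough.

For odd $r$, put $z=(c+1)/(r+2)$. Then $c$ is a mode of the binomial distribution with parameters $r$ and $z$, so
$$\binom{r-1}a\ge\frac1r\binom rc\ge\frac{z^{-c}(1-z)^{-(r-c)}}{r(r+1)}.$$
Also $\eta\le r^{O(1)}3^{-r}$, and (5.1) gives
$$\frac{w_A}n=\frac{2/3+o(1)}{(r+2)(1-z)},\qquad\frac{w_B}n=\frac{1/3+o(1)}{(r+2)z}.$$
Here $o(1)$ tends to zero as $r\to\infty$, uniformly in $c$. Since $z$ and $1-z$ are at least $1/(r+2)$, substitution yields
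$$\Lambda\ge(1-o(1))\,\frac{2^z}{z(1-z)}.$$
On the intervals $(0,\frac14]$, $[\frac14,\frac13]$, and $[\frac13,1)$, the last fraction is at least $\frac{16}3$, $\frac92\cdot2^{1/4}$, and $4\cdot2^{1/3}$, respectively. All three exceed $5$, so $\Lambda\ge4.9$ for $r\ge r_0$.

Summing over slices and comparing with (5.3) gives $m_{c-1}+m_{c+1}\ge4.9\cdot0.99\,b_c\ge4.5\,b_c$. ∎

Summing Claim 5.3 over even $c$ and applying Claim 5.1 gives
$$4.5\,|\mathcal B|\le2|T\setminus T^*|\le4.2\,|T\setminus G|,$$
which proves (5.2).

Let $G^*=T$ if $r$ is even, and $G^*=T\cup G[A]$ if $r$ is odd. By Proposition 2.4, $G^*$ is $C_L^{(r)}$-hom-free. Moreover,
$$|G|=|G^*|-|T\setminus G|+|\mathcal B|\le|G^*|-0.05\,|T\setminus G|.$$
Since $G$ is extremal, $T\subseteq G$. Then $\mathcal B=\emptyset$ by (5.2), and so $G=G^*$.

For odd $r$, Proposition 2.4 allows us to replace $G[A]$ by any $C_L^{(r)}$-hom-free $r$-graph on $A$. Thus $G[A]$ is extremal. This completes the proof of Theorem 1.2. ∎

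## 6 Concluding Remarks

### 6.1 Small odd uniformities

Sections 3 and 4 apply to every $r\ge3$. The assumption $r\ge r_0$ enters only in Section 5, where the polynomial loss in Theorem 4.1 must have $r$th root close to $1$. We have not computed $r_0$. For odd $r$ with $5\le r<r_0$, Sankar's conjecture remains open, and Theorem 1.1(3) is what we can prove.

### 6.2 Other lengths

We have not optimized $L_0(r)$, and our results do not recover the short lengths treated in [1, 2]. For long cycles, one further range remains. When $r/\gcd(r,L)$ is odd and lies strictly between $1$ and $r$, Theorem 1.1 shows only that the density is below $1/2$. The first instance is the following.

**Problem 6.1.** Determine $\pi(C_L^{(6)})$ for large $L\equiv\pm2\pmod6$.

## References

[1] L. Bodnár, J. León, X. Liu, and O. Pikhurko, *The Turán density of short tight cycles*, arXiv:2506.03223.

[2] W. Chen, J. Hou, X. Liu, Y. Zhang, and H. Zhao, *Turán numbers of 4-uniform tight even cycles minus one edge*, arXiv:2606.22828.

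[3] M. Dvořák, B. Lidický, F. Pfender, and J. Volec, *The codegree-squared density of tight cycles*, arXiv:2612.00820.

[4] P. Erdős, *On extremal problems of graphs and generalized graphs*, Israel J. Math. 2 (1964).

[5] P. Frankl, *Asymptotic solution of a Turán-type problem*, Graphs Combin. 6 (1990).

[6] J. Han, A. Lo, and N. Sanhueza-Matamala, *Covering and tiling hypergraphs with tight cycles*, Combin. Probab. Comput. 30 (2021).

[7] N. Kamčev, S. Letzter, and A. Pokrovskiy, *The Turán density of tight cycles in three-uniform hypergraphs*, Int. Math. Res. Not. (2024); arXiv:2209.08134.

[8] P. Keevash and B. Sudakov, *On a hypergraph Turán problem of Frankl*, Combinatorica 25 (2005).

[9] A. Lamaison, G. Sun, and W. Zhou, *Uniform Turán densities of tight cycles in hypergraphs*, arXiv:2612.14943.

[10] L. H. Loomis and H. Whitney, *An inequality related to the isoperimetric inequality*, Bull. Amer. Math. Soc. 55 (1949).

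[11] J. Ma and M. Rong, *The codegree Turán density of tight cycles*, arXiv:2512.23011.

[12] M. Sankar, *The Turán density of 4-uniform tight cycles*, Advances in Combinatorics 2026:4; arXiv:2411.01782.
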